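\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
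\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\newcommand{\Xn}{X_{\mathrm{tri}}^{\mathrm{n}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\invt}{[\tfrac{1}{t}]}

\title[Local models and Cohen--Macaulay sheaves on the trianguline variety]
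{Local models and Cohen--Macaulay sheaves at arbitrary points of the trianguline variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an algebraic local model for the trianguline variety of a $p$-adic field $K$ at every point, with no genericity, integrality or regularity hypothesis. The model is built from matrices satisfying $\Phi N\Phi^{-1}-qN=\sum_\tau\theta_\tau$. We use it to show that the dualizing sheaf of the normalized trianguline variety, twisted by $-[K:\Q_p]\rho$, is maximal Cohen--Macaulay everywhere, and that on the local model it is the full derived direct image from the space of triangulations. This is the local property expected from the conjecture of Emerton--Gee--Hellmann on the sheaf of finite slope $p$-adic automorphic forms. The proof rests on a normal form for the category of trianguline $(\varphi,\Gamma)$-modules with $t$ inverted, and on a vanishing theorem for tensor products of Bezrukavnikov--Mirkovi\'c tilting bundles.
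\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. We study the singularities of the trianguline variety, the local Galois-theoretic counterpart of an eigenvariety. Our goal is to describe them at all points, and to prove there a Cohen--Macaulay property that is expected from the categorical $p$-adic Langlands program.

\subsection{The problem and the main result}\label{ss:main}
Let $K/\Q_p$ be an extension of degree $d$. Let $L/\Q_p$ be a finite extension such that the set $\Sigma$ of embeddings $K\hookrightarrow L$ has $d$ elements. Fix an $n$-dimensional representation $\overline r$ of the Galois group $G_K$ over the residue field of $L$. Write $\fX_{\overline r}$ for its rigid space of framed deformations, and $\cT$ for the space of continuous characters of $K^\times$. The \emph{trianguline variety} $\Xtri\subset\fX_{\overline r}\times\cT^n$ is the Zariski closure of the set $U_{\mathrm{tri}}$ of pairs $(r,\underline\delta)$ such that $r$ is trianguline of regular parameter $\underline\delta$. It is reduced and equidimensional of dimension
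\[
e=n^2+d\,\frac{n(n+1)}{2}.
\]
The subset $U_{\mathrm{tri}}$ is Zariski open, dense, and smooth over $\cT^n$ \cite[Thm.~2.6]{BHS1}. A point is called \emph{generic} if neither $\delta_i/\delta_j$ nor $\epsilon\delta_i/\delta_j$ is algebraic for $i\neq j$, where $\epsilon$ is the cyclotomic character. This excludes the semistable non-crystalline points. It also excludes the crystalline points with a repeated Frobenius eigenvalue, where triangulations with a given parameter can move in a family.

Emerton--Gee--Hellmann \cite[\S9.6]{EGH} conjecture a Galois-theoretic formula for the sheaf of finite slope $p$-adic automorphic forms on a definite unitary group. Its factor at $p$ is a derived direct image from a compactified space of triangulations, with a twist by $d$ times the half sum $\rho$ of the positive roots. After Taylor--Wiles patching, the automorphic sheaf is maximal Cohen--Macaulay \cite[Lem.~3.8]{BHS2}. The conjecture therefore raises a purely local problem: \emph{show that the twisted direct image is concentrated in degree zero and maximal Cohen--Macaulay.} The analogue for smooth representations is the conjecture on the coherent Springer sheaf, which was recently proved by Propp \cite{Propp}.

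A Cohen--Macaulay sheaf is determined by its restriction to the complement of a subset of codimension two. So the sheaf in question can be defined without a compactification. Let $\Xn$ be the normalization of $\Xtri$, with dualizing sheaf $\omega$ and universal $(\varphi,\Gamma)$-module $D$. The sheaves
\[
\cL_i=H^0_{\varphi,\Gamma}\big((\wedge^iD)(\delta_1^{-1}\cdots\delta_i^{-1})\big)
\]
on $\Xn$ are coherent and reflexive of rank one (\S\ref{ss:sheaves}). They are the Pl\"ucker lines of the triangulation. Put
\[
\cS^+=\cHom\big((\cL_1\otimes\cdots\otimes\cL_{n-1})^{\otimes d},\cO\big),\qquad
\cS=\cHom(\cS^+,\omega).
\]
Thus $\cS^+$ is the reflexive sheaf $\cO(d\rho)$, and $\cS$ is $\omega(-d\rho)$.

\begin{theorem}[Theorem \ref{thm:CM}]\label{thm:introCM}
For all $K$, $n$ and $\overline r$, the sheaves $\cS$ and $\cS^+$ are maximal Cohen--Macaulay at every point of $\Xn$, and they are flat over the space of weights. Moreover $\Xtri$ is regular in codimension one.
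\end{theorem}

\begin{corollary}[Corollary \ref{cor:distinct}]\label{cor:intro}
Let $x=(r,\underline\delta)\in\Xtri$, and assume that $\delta_i/\delta_j$ is not algebraic for $i\ne j$. Then $\Xn$ is Cohen--Macaulay above $x$. If in addition the $\tau$-Sen weights of $r$ are pairwise distinct for each $\tau\in\Sigma$, then $\Xtri$ is normal and Cohen--Macaulay at $x$.
\end{corollary}

\begin{remark}
At generic points with regular integral weights, Breuil--Hellmann--Schraen \cite{BHS3} constructed a local model and proved that $\Xtri$ is normal and Cohen--Macaulay. The twist is locally trivial there, so their result contains Theorem \ref{thm:introCM} at those points. Wu \cite{Wu} allowed repeated integral weights at generic points and proved local irreducibility, leaving the Cohen--Macaulay property open. He \cite{He} studied points of Steinberg type, and Conti--Moakher--Quast \cite{CMQ} extended \cite{BHS3} to reductive groups under regularity hypotheses. The set of points of $\Xtri$ over a given $r$ is the subject of \cite{Qian}.
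\end{remark}

\begin{remark}
Our results are local. We do not prove that $\cS$ is the patched automorphic sheaf. For $n=3$ and generic crystalline points, such a comparison is due to Hellmann--Hernandez--Schraen \cite{HHS}. We also do not use the rigid analytic stacks of \cite{EGH}: the derived direct image is formed on the local model, to which we now turn.
\end{remark}

\subsection{Local models}
Fix $q\in L^\times$ that is not a root of unity, for instance $q=p$. We consider $n\times n$ matrices $\Phi$, $N$ and $\theta_\tau$ ($\tau\in\Sigma$), with $\Phi$ invertible, such that
\begin{equation}\label{eq:rel}
\Phi N\Phi^{-1}-qN=\sum_{\tau\in\Sigma}\theta_\tau .
\end{equation}
When all $\theta_\tau$ vanish, this is the relation of a Weil--Deligne representation. Let $Y$ be the smooth variety of solutions of \eqref{eq:rel} together with an invariant full flag. It maps to $\tg^\Sigma$, where $\tg$ is the Grothendieck resolution of $\mathfrak{gl}_n$. For $\bk\in(\Z^n)^\Sigma$ we form a fiber product
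\[
\tZ=Y\times_{\tg^\Sigma}\prod_\tau X_{w_\tau},
\]
where the $X_{w_\tau}$ are irreducible components of $\tg\times_{\mathfrak{gl}_n}\tg$ selected by $\bk$. Forgetting the flag but keeping the ordered eigenvalues gives a proper map $\pi$. Its image has a main component $Z_\bk$ (\S\ref{ss:def}).

\begin{theorem}[Theorem \ref{thm:model}]\label{thm:intromodel}
Let $x$ be any point of $\Xtri$. After enlarging $L$, there are $\bk$, a point $y\in Z_\bk(L)$ and an isomorphism
\[
\widehat\cO_{\Xtri,x}[[u_1,\dots,u_{n^2}]]\simeq\widehat\cO_{Z_\bk,y}[[u_1,\dots,u_{n^2}]].
\]
\end{theorem}

\begin{theorem}[Theorems \ref{thm:push} and \ref{thm:CM}]\label{thm:intropush}
Take the derived pullback of $\boxtimes_\tau\omega_{X_{w_\tau}}$ along $Y\to\tg^\Sigma$, twist it by $\cO(d\rho)$, and apply $R\pi_*$. The result is a maximal Cohen--Macaulay sheaf on $Z_\bk$, placed in degree zero, and it corresponds to $\cS$ under Theorem \ref{thm:intromodel}. The same holds for $\boxtimes_\tau\cO_{X_{w_\tau}}$ and $\cS^+$.
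\end{theorem}

\begin{example}
Let $n=2$, and let $r$ and $\underline\delta$ be trivial. Up to smooth factors, $Z_\bk$ is then the cone over the Segre embedding of $\mathbb{P}^1\times\mathbb{P}^{2d+1}$. Its dualizing module is attached to $\cO_{\mathbb{P}^1}(2d)$. Both $\cS$ and $\cS^+$ are attached to $\cO_{\mathbb{P}^1}(d)$ and need $d+1$ generators. So $\cS$ is neither the structure sheaf nor the dualizing sheaf.
\end{example}

The models of \cite{BHS3} and \cite{Wu} come from a map to $\tg^\Sigma$ that is formally smooth at generic points. In general it is not smooth, and we determine it exactly. The trianguline $(\varphi,\Gamma)$-modules with $t$ inverted form a hereditary category, so they are representations of a quiver. Fontaine's operators become elements of the completed path algebra. They satisfy one relation for each pair of characters with ratio $\epsilon$, and Tate duality shows that the quadratic parts of these relations are nondegenerate. We remove the higher terms by rotating monomials, as in the normal form theorems for Calabi--Yau algebras \cite{VdB}. Here a full rotation twists a monomial by $\epsilon$, so every monomial eventually leaves the finite quiver.

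\subsection{A vanishing theorem}
In general $\pi$ has fibers of positive dimension, so Theorem \ref{thm:intropush} is a statement about cohomology. It is deduced from the following result. Let $\cM$ be the Bezrukavnikov--Mirkovi\'c tilting bundle on $\tg$, normalized as in \S\ref{ss:recall}. Let $P$ be the $m$-fold fiber power of the vector bundle $\tg$ over the flag variety. Write $x_1,\dots,x_m:P\to\tg$ for the projections and $x_0$ for their sum.

\begin{theorem}[Theorem \ref{thm:vanishing}]
For every $m\ge1$, the bundle $x_0^*\cM\otimes x_1^*\cM^\vee\otimes\cdots\otimes x_m^*\cM^\vee\otimes\cO((m-1)\rho)$ on $P$ has no higher cohomology.
\end{theorem}

We apply the Beilinson--Bernstein theorem, with a generic twist, to the tensor product of $m$ copies of the sheaf of differential operators, and then reduce modulo a large prime. The twist by $(m-1)\rho$ comes from the normalization of the splitting bundles of \cite{BMR1,BMR2}. Related vanishing theorems have been derived from $\cD$-modules by Hodge theory in \cite{BY,DV}. To pass from $P$ to $Y$ we resolve the diagonal of $\tg$ by the tilting bundle, as Propp does in \cite{Propp}.

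\subsection{Outline of the paper}
In \S\ref{s:var} we define $Z_\bk$ and describe it in codimension one. In \S\ref{s:van} we prove the vanishing theorem and the Cohen--Macaulay property on $Z_\bk$. These two sections use no $p$-adic Hodge theory. In \S\ref{s:cat} we prove the normal form for trianguline $(\varphi,\Gamma)$-modules. In \S\ref{s:tri} we compare $Z_\bk$ with $\Xtri$ and deduce the main results.

\subsection{Notation}
We put $G=\GL_n$ and $\fg=\mathfrak{gl}_n$, and we identify $\fg$ with its dual by the trace form. The variety of full flags $F=(F_i)$ is $\cB$, and $\beta=\dim\cB$. The stabilizer of $F$ in $\fg$ is $\fb_F$, and $\tg=\{(F,x)\mid x\in\fb_F\}$. Dominant weights $\kappa$ give globally generated line bundles $\cO(\kappa)$, and $\cO(\rho)=\bigotimes_{i<n}\det(F_i)^{-1}$. A complex is \emph{connective} if it has no cohomology in positive degrees.

The Robba ring of $K$ with coefficients in $A$ is $\cR_A$, and $\cR=\cR_L$. A character of $K^\times$ is \emph{algebraic} if it has the form $z\mapsto\prod_\tau\tau(z)^{k_\tau}$ with $k_\tau\in\Z$. The $\tau$-weight of $\delta$ is $\wt_\tau(\delta)$, and $\wt_\tau(\epsilon)=1$. Our conventions for $\cR_A(\delta)$, $W_{\mathrm{dR}}$, $W^+_{\mathrm{dR}}$ and $D_{\mathrm{pdR}}$ are those of \cite[\S3]{BHS3}.

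\section{The varieties}\label{s:var}

In this section and the next, all assertions can be checked over an algebraic closure of $L$, and we work over that field.

\subsection{Definitions}\label{ss:def}
Let $Y$ be the variety of tuples $(F,\Phi,N,(\theta_\tau))$ satisfying \eqref{eq:rel}, where $F\in\cB$ is preserved by $\Phi\in G$ and by $N,\theta_\tau\in\fg$. Solving \eqref{eq:rel} for one $\theta_\tau$ identifies $Y$ with an open subset of the vector bundle over $\cB$ with fiber $\fb_F^{d+1}$. Hence $Y$ is smooth and irreducible of dimension $e$, and
\begin{equation}\label{eq:omegaY}
\omega_Y\simeq\cO(2d\rho).
\end{equation}
Let $\phi_i$ and $\theta_{\tau,i}$ be the scalars by which $\Phi$ and $\theta_\tau$ act on $F_i/F_{i-1}$. They define a smooth surjection $Y\to\bT:=\mathbb{G}_m^n\times(\mathbb{A}^n)^\Sigma$ with irreducible fibers. We also write $\theta_\tau$ for the map $Y\to\tg$ given by $(F,\theta_\tau)$.

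For a permutation $w$, let $X_w\subset\tg\times\cB$ be the closure of the following set of triples $(F,x,F')$: the matrix $x$ has distinct eigenvalues $x_1,\dots,x_n$ on the graded pieces of $F$, and it preserves $F'$ with eigenvalues $x_{w(1)},\dots,x_{w(n)}$.

Fix $\bk=(k_{\tau,i})\in(\Z^n)^\Sigma$. Let $w_\tau$ be the permutation with $k_{\tau,w_\tau(1)}\le\dots\le k_{\tau,w_\tau(n)}$ that keeps equal entries in their original order. Put
\[
\tZ=Y\times_{\tg^\Sigma}\prod_\tau X_{w_\tau}\subset Y\times\cB^\Sigma .
\]
Consider the scheme of tuples $(\Phi,N,(\theta_\tau),(\Fil_\tau))$ satisfying \eqref{eq:rel}, where $\Fil_\tau$ is a decreasing $\theta_\tau$-stable filtration with $\dim\gr^j_\tau=\#\{i\mid k_{\tau,i}=-j\}$. Let $A_\bk$ be its product with $\bT$. There is a proper map
\[
\pi:\tZ\to A_\bk .
\]
It forgets $F$, records the $\phi_i$ and $\theta_{\tau,i}$, and coarsens each flag $F'_\tau$ to a filtration $\Fil_\tau$. As in \cite{Wu}, repeated weights are thus handled by projecting from full flags.

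\begin{definition}
A \emph{coincidence} is an equality $\theta_{\tau,i}=\theta_{\tau,j}$ with $i<j$. We let $Z_\bk\subset A_\bk$ be the reduced closure of the image of the locus in $\tZ$ without coincidences.
\end{definition}

Away from coincidences, $\tZ\to Y$ is an isomorphism and $\pi$ is injective. So $Z_\bk$ is irreducible of dimension $e$.

\subsection{A dimension estimate}
We do not bound the dimension of $\tZ$, but only that of its image.

\begin{lemma}\label{lem:dim}
The fibers of $\pi(\tZ)\to(\mathbb{A}^n)^\Sigma$ have dimension at most $n^2+d\beta=e-dn$.
\end{lemma}

\begin{proof}
Fix the $\theta_{\tau,i}$. By \eqref{eq:rel} the eigenvalues of $N$ are the numbers $(1-q)^{-1}\sum_\tau\theta_{\tau,i}$. So $N$ and the $\theta_\tau$ lie in finitely many adjoint orbits, and we fix orbits $O\ni N$ and $O_\tau\ni\theta_\tau$. Let
\[
\Omega\subset(-O)\times(qO)\times\prod_\tau O_\tau
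\]
be the set of simultaneously triangularizable tuples $(x_j)$ with sum zero. It contains $(-\Phi N\Phi^{-1},qN,(\theta_\tau))$.

We claim that $\Omega$ is isotropic for the sum of the Kirillov--Kostant forms. Write $\Omega=G\cdot\Omega_0$, where $\Omega_0$ consists of the upper triangular tuples. By generic smoothness, the tangent space at a general point of a component of $\Omega$ is spanned, after conjugation, by the vectors $([\xi,x_j])_j$ with $\xi\in\fg$ and by vectors tangent to $\Omega_0$. A vector of the first kind pairs with any tangent vector $(v_j)$ of $\Omega$ to give $\pm\mathrm{tr}(\xi\sum_jv_j)=0$. Two vectors of the second kind pair to zero, because every subvariety of the intersection of an orbit with a Borel subalgebra is isotropic \cite[Thm.~3.3.7, Prop.~1.3.30]{CG}. This proves the claim, so
\[
\dim\Omega\le\dim O+\tfrac12\textstyle\sum_\tau\dim O_\tau .
\]
Given a point of $\Omega$, the matrix $\Phi$ lies in a coset of the centralizer of $N$, of dimension $n^2-\dim O$. The filtration $\Fil_\tau$ lies in the image of the variety of $\theta_\tau$-stable flags, which has dimension $\beta-\frac12\dim O_\tau$. There are finitely many choices for the $\phi_i$. Adding up gives the bound.
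\end{proof}

\subsection{The structure in codimension one}

\begin{proposition}\label{prop:codim1}
There is an open subset $U\subset A_\bk$ with $\dim(\pi(\tZ)\setminus U)\le e-2$ that has the following properties. The scheme $\pi^{-1}(U)$ is smooth of dimension $e$. The fiber product defining $\tZ$ is Tor-independent along $\pi^{-1}(U)$. The map $\pi$ sends $\pi^{-1}(U)$ isomorphically onto $Z^\circ:=Z_\bk\cap U$. In particular $Z_\bk$ is regular in codimension one.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dim}, the points of $\pi(\tZ)$ with at least two coincidences form a set of dimension at most $e-2$. We remove all points with at least two coincidences from $A_\bk$ and from $Y$.

Near a point of $Y$ with the single coincidence $\theta_{\tau,i}=\theta_{\tau,j}$, the kernel $E$ of $(\theta_\tau-\theta_{\tau,i})(\theta_\tau-\theta_{\tau,j})$ is a direct summand of rank two. In a basis adapted to $F$, the operator $\theta_\tau$ acts on $E$ by
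\[
\begin{pmatrix}\theta_{\tau,i}&\alpha\\0&\theta_{\tau,j}\end{pmatrix}.
\]
Put $\gamma=\theta_{\tau,i}-\theta_{\tau,j}$. A $\theta_\tau$-stable flag with prescribed ordered eigenvalues is determined by the line it induces in $E$. There are two cases.
\begin{enumerate}
\item If $k_{\tau,i}\le k_{\tau,j}$, then $F'_\tau$ and $F$ induce the same line, and $X_{w_\tau}\to\tg$ is locally an isomorphism.
\item If $k_{\tau,i}>k_{\tau,j}$, then generically $F'_\tau$ induces the eigenline $(\alpha:-\gamma)$. So $X_{w_\tau}\to\tg$ is locally the blow-up of $\alpha=\gamma=0$. This line is also induced by $\Fil_\tau$.
\end{enumerate}

Let $Y^{\mathrm{bad}}$ be the closed set of points at which $\alpha=\gamma=0$ for some $(\tau,i,j)$, and at which either $d\alpha\wedge d\gamma=0$ or two of the $\phi_l$ are equal. We show that $Y^{\mathrm{bad}}$ has codimension at least three.

If $\phi_l\ne q\phi_m$ for all $l<m$, then $\mathrm{Ad}\,\Phi-q$ is invertible on $\fb_F$. Then $Y\to\tg^\Sigma$ is smooth and $d\alpha\wedge d\gamma\ne0$. Hence $Y^{\mathrm{bad}}$ lies in the union of the sets
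\[
C=\{\gamma=0,\ \phi_l=c\phi_m\},\qquad l<m,\quad c\in\{1,q\}.
\]
Each $C$ is irreducible of codimension two, so it suffices to find a point of $C$ outside $Y^{\mathrm{bad}}$. Consider the family in which $F$ is the standard flag, $\Phi$ and the $\theta_{\tau'}$ with $\tau'\neq\tau$ are diagonal, and $N$ is the sum of a diagonal matrix and the matrix unit $E_{ij}$. On this family the coordinates of $\bT$ are free, and $\alpha=\phi_i/\phi_j-q$. If $c=1$, a general member lying in $C$ has $\alpha\ne0$. If $c=q$, it has distinct $\phi_l$, and $d\alpha\wedge d\gamma\neq0$ already on the family. This proves the bound.

The fibers of $\tZ\to Y$ now have dimension at most one. So the preimage of $Y^{\mathrm{bad}}$ in $\tZ$ has dimension at most $e-2$. Let $U$ be the complement of its image. Locally $\pi^{-1}(U)$ is either $Y$ or the blow-up of $Y$ along a smooth center of codimension two, and the fiber product is transversal. The locus without coincidences is dense in it.

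Finally, $\pi$ is a monomorphism over $U$. Indeed, where all $\theta_\tau$ are regular, each flag is a function of a $\theta_\tau$ and its ordered eigenvalues. At the other points the $\phi_l$ are distinct, so $F$ is a function of $\Phi$ and its ordered eigenvalues. Then $F'_\tau$ is recovered from $F$ in case (1) and from $\Fil_\tau$ in case (2). A proper monomorphism is a closed immersion, which completes the proof.
\end{proof}

\section{Cohomology vanishing}\label{s:van}

We now prove that the twisted direct images from $\tZ$ are Cohen--Macaulay sheaves.

\subsection{Tilting bundles}\label{ss:recall}
The results recalled here are stated in the literature for $\mathfrak{sl}_n$. Once $n$ is invertible, passing to $\mathfrak{gl}_n$ multiplies $\tg$ by an affine line.

Let $\cV$ be the dual of the vector bundle $\tg\to\cB$, and let $\ft$ be the Cartan algebra. Let $\tD$ be the universal sheaf of twisted crystalline differential operators on $\cB$. It contains $\Sym\,\ft$ in its center, and $\gr\,\tD=\Sym\,\cV$. Over an algebraically closed field $\Bbbk$ of characteristic $\ell>n$, it is an Azumaya algebra of rank $\ell^{2\beta}$ on $\tg^{(1)}\times_{\ft^{*(1)}}\ft^*$ \cite[\S2.3]{BMR1}. For an integral weight $\lambda$, the formal neighborhood of $\cB^{(1)}\times\{\lambda\}$ in this scheme is identified with that of the zero section in $\tg^{(1)}$. There $\tD$ has a splitting module $M_\lambda$ \cite[Thm.~5.1.1]{BMR1}, which we normalize by
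\[
M_\lambda|_{\cB^{(1)}}=\mathrm{Fr}_*\cO(\lambda).
\]
Since $H^1(\tg,\cO)=0$, this determines the $\tD$-module $M_\lambda$ up to isomorphism. The splitting module used in \cite{BMR2,BM} is $M_\lambda\otimes\cO_{\cB^{(1)}}(\rho)$; for $\lambda=-\rho$ that module is the trivial bundle with fiber the Steinberg module.

\begin{theorem}[Bezrukavnikov--Riche, Bezrukavnikov--Mirkovi\'c]\label{thm:known}\leavevmode
\begin{enumerate}
\item \textup{(\cite[\S1 and Thm.~2.2.1]{BR})} The varieties $X_w$ are Cohen--Macaulay. For a simple reflection $s$, let $T_s$ be the endofunctor of $D^b\mathrm{Coh}(\tg)$ with kernel $\cO_{X_s}$. The $T_s$ and the twists by line bundles define an action of the extended affine braid group. The functor with kernel $\cO_{X_w}$ is a composite of the $T_s$ along a reduced word, and the functor with kernel $\omega_{X_w}$ is a composite of the $T_s^{-1}$ along a reduced word.
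\item \textup{(\cite[\S\S1.4--1.5]{BM})} There is a $G\times\mathbb{G}_m$-equivariant vector bundle $\cM$ on $\tg$, defined over $\Z[1/n!]$, such that $\cM^\vee$ is a tilting generator. The category
\[
D^{\le0}_{\mathrm{ex}}=\{\cG\in D^b\mathrm{Coh}(\tg)\mid R\Gamma(\cM\otimes\cG)\text{ is connective}\}
\]
contains $\cO$ and is stable under positive affine braids.
\item \textup{(\cite[\S1.6]{BM})} Suppose that $0<\langle\lambda+\rho,\alpha^\vee\rangle<\ell$ for all positive roots $\alpha$. Then, on the formal neighborhood of the zero section over $\Bbbk$, the bundles $\cM$ and $M_\lambda\otimes\cO(\rho)$ have the same indecomposable summands.
\end{enumerate}
\end{theorem}

To fix conventions: for $n=2$ the summands of $\cM$ are $\cO$ and $\cO(1)$, and $T_s^{-1}\cO(1)=\cO(-1)$. By (2), every object of $D^{\le0}_{\mathrm{ex}}$ is represented by a complex of sums of copies of $\cM^\vee$ in degrees $\le0$.

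\begin{lemma}\label{lem:positive}
Let $\kappa$ be a dominant weight in the root lattice, and let $\mathrm{pr}:\tg\times\cB\to\tg$ be the projection. Then $R\mathrm{pr}_*(\cO_{X_w}\otimes\cO_\cB(\kappa))$ and $R\mathrm{pr}_*(\omega_{X_w}\otimes\cO_\cB(\kappa))$ lie in $D^{\le0}_{\mathrm{ex}}$.
\end{lemma}

\begin{proof}
These objects arise from $\cO(\kappa)$ by applying the $T_s$, respectively the $T_s^{-1}$, along a reduced word for some permutation $u$. Twisting by $\cO(\kappa)$ is a positive braid, which settles the first case. If $s$ fixes $\kappa$, then $T_s$ commutes with this twist and fixes $\cO$. In the second case we may therefore take $u$ minimal in its coset modulo the stabilizer of $\kappa$. The twist followed by the inverse braid is then the canonical lift of the shortest element in a coset of the finite Weyl group in the affine Weyl group. So it is a positive braid. (Its value on $\cO$ is the usual costandard exotic sheaf.)
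\end{proof}

\subsection{Fiber powers of the Grothendieck resolution}
Let $P=\tg\times_\cB\cdots\times_\cB\tg$ with $m\geq1$ factors. Let $x_1,\dots,x_m:P\to\tg$ be the projections, and let $x_0=x_1+\dots+x_m$.

\begin{theorem}\label{thm:vanishing}
The bundle $\cE=x_0^*\cM\otimes\bigotimes_{j=1}^mx_j^*\cM^\vee\otimes\cO((m-1)\rho)$ satisfies $H^i(P,\cE)=0$ for $i>0$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction modulo $\ell$.}
Let $\Kos$ be the Koszul complex on $P$ of the coordinates of $\fg^m$. The map $P\to\fg^m$ is proper, so the $H^i(P,\cE)$ are finitely generated graded $\cO(\fg^m)$-modules. By the graded Nakayama lemma, it suffices to show that $R\Gamma(\cE\otimes\Kos)$ is connective. This complex is defined over $\Z[1/n!]$ and has finitely generated cohomology there. So it suffices to prove that it is connective over an algebraically closed field $\Bbbk$ of large characteristic $\ell$.

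\emph{Step 2: a generically acyclic sheaf.}
Over $\Z[1/n!]$, put
\[
\cN=\tD\otimes_{\cO_\cB}\cdots\otimes_{\cO_\cB}\tD\qquad(m\text{ factors}),
\]
where the tensor products use the left module structures. The sheaf $\cN$ has $m$ commuting right actions of $\tD$. It also has a left action, by the Leibniz rule, that commutes with them. It is filtered with $\gr\,\cN=\Sym(\cV^{\oplus m})=\cO_P$. By the spectral sequence of the filtration, each $H^i(\cB,\cN)$ is a finitely generated right $U(\fg)^{\otimes m}$-module.

Let $H=(\Sym\,\ft)^{\otimes m}$. Its action commutes with that of $U(\fg)^{\otimes m}$. Over an algebraic closure of $\mathrm{Frac}\,H$, the sheaf $\cN$ is a quasi-coherent twisted right $\cD$-module on $\cB^m$, supported on the diagonal. Its twist pairs integrally with no coroot, so it has no higher cohomology by the Beilinson--Bernstein theorem \cite{BB}. By finite generation, a single nonzero $f\in H$ kills $H^i(\cB,\cN)$ for all $i>0$. Since $\cN$ is flat over $\Z$, the complex $R\Gamma(\cN_\Bbbk)[1/f]$ is connective.

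Choose dominant integral weights $\lambda_1,\dots,\lambda_m$ with $f(\lambda_1,\dots,\lambda_m)\ne0$, and put $\lambda_0=\sum_j\lambda_j$. For large $\ell$, this value of $f$ is nonzero in $\Bbbk$, and $\lambda_0,\dots,\lambda_m$ all satisfy the hypothesis of Theorem \ref{thm:known}(3).

\emph{Step 3: $\cN$ is a splitting module.}
We now work over $\Bbbk$. The centers of the $m$ right actions make $\cN$ a sheaf on $P^{(1)}\times_{(\ft^{*(1)})^m}(\ft^*)^m$. The algebra $\tD$ is locally free of rank $\ell^\beta$ over the subalgebra generated by $\cO_\cB$ and the center. So $\cN$ is locally free of rank $\ell^{(m+1)\beta}$. In a tensor product of $\tD$-modules, the actions of $\ft$ add and the $\ell$-curvatures add. Hence the center of the left action acts through $x_0$. Comparing ranks, $\cN$ is a splitting module for $x_0^*\tD\otimes\bigotimes_jx_j^*\tD^{\mathrm{op}}$.

Let $\widehat\cN$ be its completion along $\cB^{(1)}\times\{(\lambda_1,\dots,\lambda_m)\}$. From now on we omit Frobenius twists. On the formal neighborhood of the zero section in $P$ we have
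\begin{equation}\label{eq:split}
\widehat\cN\simeq\cE'\otimes\cJ,\qquad \cE'=x_0^*M_{\lambda_0}\otimes\bigotimes_{j=1}^m x_j^*M_{\lambda_j}^\vee,
\end{equation}
for a line bundle $\cJ$. The complex $R\Gamma(\widehat\cN\otimes\Kos)$ is a direct summand of $R\Gamma(\cN\otimes\Kos)[1/f]$. It is therefore connective by Step 2.

The bundle $\cJ$ is trivial on $\cB$. Indeed, the $j$-th factor of $\cN$ restricts there to $\mathrm{Fr}_*\cO(\lambda_j)\otimes(\mathrm{Fr}_*\cO(\lambda_j))^\vee$, and the tensor product of the $\cO(\lambda_j)$ over $\cO_\cB$ is $\cO(\lambda_0)$. Moreover $g^*\cJ\simeq\cJ$ for all $g\in G(\Bbbk)$. This holds because $\cN$ is $G$-equivariant and, by uniqueness, $g^*M_\lambda\simeq M_\lambda$ as $\tD$-modules.

\emph{Step 4: removing $\cJ$.}
Let $\fm$ be the ideal of the zero section of $P$. We claim that $\cJ$ is trivial modulo $\fm^{m\beta+1}$ if $\ell$ is large. Suppose that it is trivial modulo $\fm^j$, with $1\le j\le m\beta$. Since $\cO_P$ is graded, global units modulo $\fm^j$ lift modulo $\fm^{j+1}$. So the kernel of the restriction map on Picard groups is $H^1(\cB,\Sym^j(\cV^{\oplus m}))$, and $\cJ$ gives a $G$-invariant class in this space.

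The bundle $\Sym^j(\cV^{\oplus m})$ is filtered by line bundles $\cO(\mu)$, where $\mu$ is a sum of positive roots. By Bott's theorem, in characteristic zero $H^1(\cO(\mu))$ has nonzero invariants only if $-\mu$ is a simple root. So the space has no invariants in characteristic zero. The same then holds for large $\ell$, as only finitely many $j$ are involved. This proves the claim.

Locally on $\cB$, the homology of the graded complex $\Kos$ is an exterior algebra on $m\beta$ generators of internal degree one. Hence $\Kos$ is quasi-isomorphic to its quotient by the part of internal degree $>m\beta$. This quotient is a complex of modules killed by $\fm^{m\beta+1}$. By the claim and \eqref{eq:split}, $R\Gamma(\cE'\otimes\Kos)\simeq R\Gamma(\widehat\cN\otimes\Kos)$ is connective.

By Theorem \ref{thm:known}(3), the completion of $\cE$ is a direct summand of a sum of copies of $\cE'$. Here the twists cancel, since $\rho-m\rho+(m-1)\rho=0$. So $R\Gamma(\cE\otimes\Kos)$ is connective, as required in Step 1.
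\end{proof}

\begin{corollary}\label{cor:glue}
We have $H^i\big(Y,\cO(d\rho)\otimes\bigotimes_\tau\theta_\tau^*\cM^\vee\big)=0$ for $i>0$.
\end{corollary}

\begin{proof}
Take $m=d+1$, and write a point of $P$ as $(F,qN,(\theta_\tau))$. Thus $x_1=qN$ and $x_0=qN+\sum_\tau\theta_\tau$. Define
\[
\psi:G\times P\to\tg\times\tg,\qquad \psi=\big((\Phi F,\Phi N\Phi^{-1}),\,(F,x_0)\big).
\]
The preimage of the diagonal $\Delta$ is $Y$. It has codimension $n^2=\dim\tg$ in the smooth variety $G\times P$, so $L\psi^*\cO_\Delta=\cO_Y$.

As $\cM^\vee$ is a tilting generator, the bar construction over its endomorphism algebra gives a left resolution of $\cO_\Delta$ by direct sums of copies of $\cM^\vee\boxtimes\cM$. By equivariance, $\psi^*(\cM^\vee\boxtimes\cM)\simeq x_1^*\cM^\vee\otimes x_0^*\cM$. So the sheaf in the statement has a left resolution by sums of copies of $\cO_G\boxtimes\cE$. These have no higher cohomology by Theorem \ref{thm:vanishing}. Since $G\times P$ has finite cohomological dimension, the corollary follows.
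\end{proof}

\subsection{The direct images}
Let $h:Y\times\cB^\Sigma\to(\tg\times\cB)^\Sigma$ be induced by the $\theta_\tau$. Put
\[
\cK^+=Lh^*(\boxtimes_\tau\cO_{X_{w_\tau}})\otimes\cO_Y(d\rho),\qquad
\cK=Lh^*(\boxtimes_\tau\omega_{X_{w_\tau}})\otimes\cO_Y(d\rho).
\]
These complexes are supported on $\tZ$. Let $A'\supset A_\bk$ be the smooth variety obtained by dropping the condition that $\Fil_\tau$ is $\theta_\tau$-stable. It is projective over an affine variety, and $\pi$ extends to a proper map $Y\times\cB^\Sigma\to A'$. Put $S^+=R\pi_*\cK^+$ and $S=R\pi_*\cK$.

\begin{theorem}\label{thm:push}
The complexes $S^+$ and $S$ are Cohen--Macaulay sheaves of dimension $e$, placed in degree zero, with support $Z_\bk$. If $j:Z^\circ\to Z_\bk$ is the inclusion, then
\[
S^+=j_*\cO(d\rho),\qquad S=j_*\,\omega_{Z^\circ}(-d\rho).
\]
\end{theorem}

\begin{proof}
We first show that both complexes are connective. It suffices to check this on global sections, after twisting by high and divisible powers of an ample line bundle on $A'$. Such a power pulls back to $\boxtimes_\tau\cO_\cB(\kappa_\tau)$, with each $\kappa_\tau$ dominant and in the root lattice. By base change, the derived global sections are
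\[
R\Gamma\Big(Y,\cO(d\rho)\otimes\bigotimes_\tau L\theta_\tau^*\cG_\tau\Big),
\]
where the tensor products are derived and $\cG_\tau$ is one of the complexes in Lemma \ref{lem:positive}. Represent each $\cG_\tau$ by a complex of sums of copies of $\cM^\vee$ in degrees $\le0$. Corollary \ref{cor:glue} then shows that the result is connective.

Next we apply Grothendieck duality $\mathbb{D}$. The variety $X_w$ is Cohen--Macaulay of codimension $\beta$ in $\tg\times\cB$, and $\omega_{\tg}$ is trivial. So the $\cO$-linear dual of $\cO_{X_w}$ is $\omega_{X_w}\otimes\omega_\cB^{-1}[-\beta]$. Together with \eqref{eq:omegaY}, this gives $\mathbb{D}\cK^+\simeq\cK[e]$. Hence
\[
\mathbb{D}S^+\simeq S[e],\qquad \mathbb{D}S\simeq S^+[e].
\]
By Lemma \ref{lem:dim}, the supports have dimension at most $e$. The dual of a connective complex with such support lies in degrees $\ge-e$. So $S$ and $S^+$ are sheaves. As each has its dual in the single degree $-e$, they are Cohen--Macaulay of pure dimension $e$.

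By Proposition \ref{prop:codim1}, outside a subset of dimension at most $e-2$ the sheaf $S^+$ is the line bundle $\cO(d\rho)$ on $Z^\circ$. The remaining assertions follow from the Cohen--Macaulay property and duality.
\end{proof}

\section{A normal form for trianguline $(\varphi,\Gamma)$-modules}\label{s:cat}

In this section we identify the trianguline $(\varphi,\Gamma)$-modules over $\cR\invt$ with solutions of \eqref{eq:rel}. We list three properties that determine such a category, and then check them on both sides.

\subsection{Marked categories}
Fix a finite set $I$ and a partially defined injection $\sigma:I\dashrightarrow I$ without cycles. Fix also scalars $s_{\tau,a}\in L$, for $\tau\in\Sigma$ and $a\in I$, with $s_{\tau,\sigma a}=s_{\tau,a}$. Put $\Sigma_{ab}=\{\tau\mid s_{\tau,a}=s_{\tau,b}\}$.

Let $\cC$ be an $L$-linear abelian category whose objects have finite length, with simple objects $S_a$, $a\in I$. Suppose we are given exact $L$-linear functors $V_\tau$ from $\cC$ to vector spaces, with $\dim V_\tau(S_a)=1$. Suppose also that $V_\tau$ has a natural endomorphism $\theta_\tau$ that acts on $V_\tau(S_a)$ by $s_{\tau,a}$. Let $\nu_\tau$ be the nilpotent part of $\theta_\tau$. After choosing bases of the $V_\tau(S_a)$, the action of the $\nu_\tau$ on an extension defines a linear map
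\[
\res:\Ext^1(S_a,S_b)\to L^{\Sigma_{ab}}.
\]
We denote its kernel by $E(a,b)$.

\begin{definition}\label{def:marked}
We call $(\cC,V_\tau,\theta_\tau)$ a \emph{marked category} of type $(I,\sigma,s)$ if the following conditions hold.
\begin{enumerate}
\item The functors $\Ext^1(M,-)$ are right exact. The space $\Ext^1(S_a,S_b)$ has dimension $d$ if $a\ne b$, and $d+1$ if $a=b$.
\item The map $\res$ is surjective if $b\ne\sigma a$. If $b=\sigma a$, its image is a hyperplane $\sum_\tau c_\tau z_\tau=0$ with all $c_\tau\ne0$.
\item For $b=\sigma a$ and any $c\in I$, the pairing $E(c,b)\times E(a,c)\to L$ defined below is perfect.
\end{enumerate}
\end{definition}

To define the pairing, take $\xi'\in E(c,b)$ and $\xi\in E(a,c)$. By (1) there is an object $M$ with a filtration $S_b\subset M_2\subset M$ such that $M_2$ has class $\xi'$ and $M/S_b$ has class $\xi$. On $V_\tau(M)$, the operator $\nu_\tau$ factors through a map $V_\tau(S_a)\to V_\tau(S_b)$, so it is given by a scalar $z_\tau$. The object $M$ is unique up to adding a class in $\Ext^1(S_a,S_b)$. Hence $\langle\xi',\xi\rangle=\sum_\tau c_\tau z_\tau$ is well defined, and it is bilinear. By (1) and (2), the two spaces in (3) have the same dimension.

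\begin{proposition}\label{prop:normal}
Any two marked categories of the same type are equivalent, compatibly with the pairs $(V_\tau,\theta_\tau)$.
\end{proposition}

\begin{proof}
\emph{Step 1: generators and relations.}
By (1) and Gabriel's description of hereditary length categories \cite{Gabriel}, $\cC$ is the category of finite-dimensional continuous modules over a completed path algebra $\Lambda$. Let $e_a$ be the vertex idempotents and $J$ the radical. Then $e_b(J/J^2)e_a$ is dual to $\Ext^1(S_a,S_b)$.

Each $V_\tau$ is isomorphic to the forgetful functor, since both are pro-represented by the sum of the projective covers of the $S_a$. So $\theta_\tau$ is an element of $\Lambda$, well defined up to conjugation. By conjugacy of lifts of idempotents, we may assume that its semisimple part is $s_\tau=\sum_as_{\tau,a}e_a$. Then $\nu_\tau$ has components $\nu_{\tau,ba}\in e_bJe_a$ for $\tau\in\Sigma_{ab}$. Their classes modulo $J^2$ are the coordinates of $\res$. Since $\sigma$ has no cycles, conjugating by diagonal units makes all the $c_\tau$ in (2) equal to $1$.

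For each pair $(a,b)$, choose elements $x\in e_bJe_a$ that lift a basis of $E(a,b)^*$. Let $\widehat\Lambda$ be the completed path algebra on the arrows $x$, of weight one, and $\nu_{\tau,ba}$, of weight two. By (2), $\widehat\Lambda\to\Lambda$ is surjective. For each $a$ in the domain of $\sigma$, its kernel contains an element $r_a\in e_{\sigma a}\widehat\Lambda e_a$ with linear part $\sum_\tau\nu_{\tau,\sigma a,a}$. The $r_a$ generate the kernel as a closed ideal, because $\widehat\Lambda/(r_a)$ is a completed path algebra with the same cotangent space as $\Lambda$.

Evaluate $r_a$ on the objects $M$ that define the pairing. This shows that the part of $r_a$ that is quadratic in the $x$ is minus the sum over $c$ of the pairings in (3). The map $(a,c)\mapsto(c,\sigma a)$ is a partial injection of $I\times I$ without cycles. So we can choose the bases successively along its orbits, each dual to the previous one. To every arrow $x:a\to c$ with $\sigma a$ defined, this attaches an arrow $x^*:c\to\sigma a$. We obtain
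\[
r_a=r_a^0+(\text{terms of weight}\ge3),\qquad
r^0_a=\sum_\tau\nu_{\tau,\sigma a,a}+\sum_{c}\sum_{x:a\to c}x^*x .
\]
The algebra $\widehat\Lambda$ and the elements $r_a^0$ depend only on the type. It remains to find an automorphism of $\widehat\Lambda$ that sends each $r_a$ to $r_a^0$ and each $s_\tau+\nu_\tau$ to a conjugate.

\emph{Step 2: removing the higher terms.}
Suppose that $r_a\equiv r_a^0$ modulo weight $\geq m$ for all $a$, where $m\ge3$. Consider a term of weight $m$ in $r_a$. Write it as $yz$, where $z:a\to c$ is its first arrow and $y$ is a scalar multiple of a path from $c$ to $\sigma a$. We compute modulo weight $>m$.

If $z=x$ has weight one, substitute $x^*\mapsto x^*-y$. This subtracts $yz$ from $r_a$. If $\sigma c$ is defined, it also subtracts $x^{**}y$ from $r_c$.

If $z=\nu_{\tau,ca}$, then $y$ commutes with $s_\tau$. Substitute $\nu_\tau\mapsto(1-y)\nu_\tau(1-y)^{-1}$. This subtracts $yz$ from $r_a$. If $\sigma c$ is defined, it also adds $\nu_{\tau,\sigma c,\sigma a}\,y$ to $r_c$.

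Neither substitution has any other effect in weights $\le m$. Thus a term passing through the vertices $(a_0,a_1,\dots,a_j)$, with $a_j=\sigma a_0$, is replaced by a term passing through $(a_1,\dots,a_j,\sigma a_1)$. It disappears if $\sigma a_1$ is not defined. After $j$ such steps, every vertex has been moved by $\sigma$. As $I$ is finite and $\sigma$ has no cycles, the term disappears after finitely many steps.

In this way we remove the finitely many terms of weight $m$. The substitutions used differ from the identity by operators that raise weights by at least $m-2$. So their product over all $m$ converges, as do the conjugating units. The limit is the required automorphism.
\end{proof}

\subsection{Matrices}
Choose distinct $\phi_a\in L^\times$, for $a\in I$, such that $\phi_b=q\phi_a$ if and only if $b=\sigma a$. Let $S_a$ be the one-dimensional solution of \eqref{eq:rel} with $\Phi=\phi_a$ and $\theta_\tau=s_{\tau,a}$. Let $\cC_{\mathrm{mat}}$ be the category of finite-dimensional solutions $(V,\Phi,N,(\theta_\tau))$ whose composition factors are among the $S_a$. We take $V_\tau=V$ for all $\tau$.

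\begin{lemma}\label{lem:mat}
The category $\cC_{\mathrm{mat}}$ is marked.
\end{lemma}

\begin{proof}
Eliminating one $\theta_\tau$ makes $\cC_{\mathrm{mat}}$ a Serre subcategory of the modules over a free algebra on $d+1$ generators. This gives (1).

For $a\ne b$, split an extension by the eigenspaces of $\Phi$. Its class is given by the off-diagonal entries $N_{ba}$ of $N$ and $z_\tau$ of $\theta_\tau$, subject to $\sum_\tau z_\tau=(\phi_b/\phi_a-q)N_{ba}$. For $a=b$, write $\Phi=\phi_a(1+u)$ with $u$ nilpotent; then $u$ and the $z_\tau$ are free. In all cases $\res=(z_\tau)_{\tau\in\Sigma_{ab}}$. This gives (2), with $c_\tau=1$.

Now let $b=\sigma a$. If $c=a$ or $c=b$, the two spaces in (3) are lines, with coordinates $u$ and $N_{ba}$. By \eqref{eq:rel} the pairing is $\mp q\,uN_{ba}$, so it is perfect. Otherwise the two spaces have free coordinates $z_\tau$ and $z'_\tau$, for $\tau\notin\Sigma_{ac}$. In an eigenbasis of $\Phi$ on $M$ we have
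\[
\theta_\tau=\begin{pmatrix}s_{\tau,a}&z'_\tau&z''_\tau\\0&s_{\tau,c}&z_\tau\\0&0&s_{\tau,a}\end{pmatrix},\qquad\sum_\tau z''_\tau=0 .
\]
The nilpotent part is given by $z''_\tau$ for $\tau\in\Sigma_{ac}$, and by $z''_\tau+z'_\tau z_\tau/(s_{\tau,a}-s_{\tau,c})$ for the other $\tau$. So the pairing is $\sum_{\tau\notin\Sigma_{ac}}z'_\tau z_\tau/(s_{\tau,a}-s_{\tau,c})$, which is perfect.
\end{proof}

\subsection{$(\varphi,\Gamma)$-modules}\label{ss:phigamma}
Let $I$ be a finite set of classes of characters $K^\times\to L^\times$ modulo algebraic characters. Put $\sigma a=a\epsilon$ whenever this class lies in $I$. No nonzero power of $\epsilon$ is algebraic, so $\sigma$ has no cycles. For $\delta\in a$, the $(\varphi,\Gamma)$-module $S_a=\cR(\delta)\invt$ depends only on $a$. These objects are simple and pairwise non-isomorphic. Let $\cC_I$ be the category of their successive extensions.

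Fix a set of representatives of $L/\Z$, and let $s_{\tau,a}$ be the representative of $\wt_\tau(\delta)$. Write $W_\tau(M)$ for the $\tau$-part of $W_{\mathrm{dR}}(M)$. The functor $W_\tau$ is an exact and faithful tensor functor. By \cite[\S3]{Fontaine}, $W_\tau(M)$ and its Galois stable lattices split according to the Sen weights modulo $\Z$. For each $s=s_{\tau,a}$, fix a rank one lattice $W^+_s$ of Sen weight $s$, and let $W_s=W_s^+\invt$. Put
\[
V_\tau(M)=\bigoplus_sD_{\mathrm{pdR}}\big(W_\tau(M)\otimes W_s^{-1}\big).
\]
On the summand of index $s$, let $\theta_\tau=s+\nu_\tau$, where $\nu_\tau$ is Fontaine's nilpotent operator.

\begin{lemma}\label{lem:phigamma}
The category $\cC_I$ is marked.
\end{lemma}

\begin{proof}
We use the Euler characteristic formula and Tate duality for $(\varphi,\Gamma)$-modules \cite{Liu}. For a $(\varphi,\Gamma)$-module $D$ over $\cR$, put $W^+=W^+_{\mathrm{dR}}(D)$ and $W=W^+\invt$. The cohomology of $B$-pairs \cite{Nak1,Nak2} gives an exact sequence
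\begin{equation}\label{eq:les}
H^0(G_K,W/W^+)\to H^1(D)\to H^1(D\invt)\to H^1(G_K,W/W^+)\to H^2(D)\to0 .
\end{equation}
If all integral Sen weights of $D$ are $\le0$, then $W/W^+$ has no cohomology, so $H^i(D)=H^i(D\invt)$ for $i\le 1$ and $H^2(D)=0$. If they are all $\ge1$, then $W^+$ has no cohomology.

(1) We have $\Ext^1(M,M')=H^1(M^\vee\otimes M')$, and we compute this on lattices whose integral weights are $\le0$. The vanishing of $H^2$ gives right exactness. The Euler characteristic formula gives the dimensions.

(2) Let $D=\cR(\eta)$, where $\eta$ lies in the class $b/a$ and all its integral weights equal $1$. Then $H^1(G_K,W/W^+)=H^1(G_K,W)=L^{\Sigma_{ab}}$, and the third map in \eqref{eq:les} is $\res$. Its cokernel $H^2(D)$ is dual to $H^0(\cR(\epsilon\eta^{-1}))$. This is zero unless $\eta=\epsilon$, in which case it is a line. In that case $H^2(\cR(\epsilon\tau^{-1}))=0$ for each $\tau$. The inclusion $\cR(\epsilon)\subset\cR(\epsilon\tau^{-1})$ changes $W^+$ only at $\tau$. So the $\tau$-component of $H^1(G_K,W/W^+)$ surjects onto $H^2(D)$, which means that $c_\tau\neq0$.

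(3) After a twist, $a$ is the trivial class and $b$ is the class of $\epsilon$. Choose $\eta\in c$ with all its integral weights equal to $0$, so that $H^1(\cR(\eta))=\Ext^1(S_a,S_c)$. Suppose that $\xi\in E(a,c)$ pairs to zero with all of $E(c,b)$.

Let $D_2$ be any extension of $\cR(\eta)$ by $\cR(\epsilon)$. The integral weights of $\epsilon\eta^{-1}$ equal $1$, so $W_{\mathrm{dR}}^+(D_2)$ splits. Thus the class of $D_2\invt$ lies in $E(c,b)$. Form $M$ as in the definition of the pairing. Since the pairing vanishes, (2) lets us modify $M$ so that all $\nu_\tau$ vanish on it. Then
\[
W_{\mathrm{dR}}(M)\simeq W_{\mathrm{dR}}(D_2\invt)\oplus W_{\mathrm{dR}}(\cR\invt).
\]
By Berger's equivalence with $B$-pairs \cite{Berger}, the lattice $W^+_{\mathrm{dR}}(D_2)\oplus W^+_{\mathrm{dR}}(\cR)$ defines a $(\varphi,\Gamma)$-module inside $M$. It is an extension of $\cR$ by $D_2$, and its image in $H^1(\cR(\eta))$ is $\xi$. So $\xi\cup[D_2]=0$ in $H^2(\cR(\epsilon))$. As $D_2$ was arbitrary, Tate duality gives $\xi=0$. The two spaces have the same dimension, so the pairing is perfect.
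\end{proof}

Combining Proposition \ref{prop:normal} with Lemmas \ref{lem:mat} and \ref{lem:phigamma}, we obtain the normal form.

\begin{theorem}\label{thm:equiv}
There is an $L$-linear equivalence $\cC_I\simeq\cC_{\mathrm{mat}}$ under which $(V_\tau,\theta_\tau)$ is isomorphic to $(V,\theta_\tau)$ for every $\tau\in\Sigma$.
\end{theorem}

The equivalence involves choices. We do not claim or use that it respects tensor products.

\section{Applications to the trianguline variety}\label{s:tri}

We now transport the results of \S\ref{s:var} and \S\ref{s:van} to $\Xtri$.

\subsection{Deformations}\label{ss:deform}
Let $x=(r,\underline\delta)$ be an $L$-point of $\fX_{\overline r}\times\cT^n$, and put $D_x=D_{\mathrm{rig}}(r)$. We assume:
\begin{itemize}
\item[(a)] $D_x\invt$ has a filtration with graded pieces $\cR(\delta_1)\invt,\dots,\cR(\delta_n)\invt$;
\item[(b)] for each $\tau$, the $\tau$-Sen polynomial of $r$ is $\prod_i(T-\wt_\tau(\delta_i))$.
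\end{itemize}
After enlarging $L$, every point of $\Xtri$ satisfies (a) by \cite[Thm.~6.3.13]{KPX}. The identity (b) holds on all of $\Xtri$ by \cite[Prop.~2.9]{BHS1}. Let $a_i$ be the class of $\delta_i$, let $I=\{a_1,\dots,a_n\}$, and put $k_{\tau,i}=\wt_\tau(\delta_i)-s_{\tau,a_i}\in\Z$. We fix an equivalence as in Theorem \ref{thm:equiv}.

Let $A$ be a finite local $L$-algebra. By \cite{Berger}, a $(\varphi,\Gamma)$-module $D_A$ over $\cR_A$ is equivalent to the pair consisting of $M_A=D_A\invt$ and the lattice $W^+_{\mathrm{dR}}(D_A)$ (see also \cite[Prop.~3.5.1]{BHS3}). Suppose that $M_A$ lies in $\cC_I$. Apply \cite[Lem.~3.2.2]{BHS3} to each summand in the definition of $V_\tau$. It shows that the lattices correspond to families of $\theta_\tau$-stable filtrations $\Fil_\tau$ of the $V_\tau(M_A)$, with graded pieces free over $A$. By \cite[Lem.~3.7.5]{BHS3}, the $\tau$-Sen polynomial of $D_A$ is
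\begin{equation}\label{eq:sen}
\prod_j\det\big(T+j-\theta_\tau\mid\gr_\tau^j\big).
\end{equation}
The equivalence of Theorem \ref{thm:equiv} is $L$-linear and exact, so it preserves actions of $A$ and flatness over $A$. It therefore identifies such modules $D_A$ with tuples $(V_A,\Phi,N,(\theta_\tau),(\Fil_\tau))$ over $A$, compatibly with change of $A$.

In rank one, this identifies the deformations $\delta_{A,i}$ of $\delta_i$ with the deformations $(\phi_i,(\theta_{\tau,i})_\tau)$ of $(\phi_{a_i},(s_{\tau,a_i})_\tau)$. By \eqref{eq:sen},
\begin{equation}\label{eq:wt}
\wt_\tau(\delta_{A,i})=\theta_{\tau,i}+k_{\tau,i}.
\end{equation}
Triangulations of $M_A$ with graded pieces $\cR_A(\delta_{A,i})\invt$ then correspond to invariant flags $F$ of $V_A$ with these scalars on $F_i/F_{i-1}$.

Choose a basis of the space $V$ attached to $D_x$. By (b) and \eqref{eq:sen} we obtain a point $y\in A_\bk(L)$. Let $R$ be the complete local ring that classifies deformations of $x$ together with a lift of this basis. It is a power series ring in $n^2$ variables over $\widehat\cO_{\fX_{\overline r}\times\cT^n,x}$. Deformations of an \'etale $(\varphi,\Gamma)$-module are \'etale. So $R$ is also a power series ring in $n^2$ variables over $\widehat\cO_{A_\bk,y}$, the variables now accounting for the framing of the Galois representation.

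\subsection{The local model}
Let $\mathfrak{U}$ be an affinoid neighborhood of $x$ in $\fX_{\overline r}\times\cT^n$, with universal $(\varphi,\Gamma)$-module $D$. Put $D^{(i)}=(\wedge^iD)(\delta_1^{-1}\cdots\delta_i^{-1})$. By \cite[\S4.4]{KPX}, the cohomology of a $(\varphi,\Gamma)$-module over $\mathfrak{U}$ is computed by a complex of finite projective modules in degrees $0,1,2$, compatibly with base change.

\begin{theorem}\label{thm:model}
The ideals of $R$ defined by $\Xtri$ and by $Z_\bk$ are equal.
\end{theorem}

\begin{proof}
Both ideals are radical, by excellence. So it suffices to compare the closed subsets of $\Spec\,R$ that they define. On every irreducible component of either subset, the functions $\theta_{\tau,i}$ are algebraically independent over $L$. For $Z_\bk$ this holds because $Y\to\bT$ is dominant. For $\Xtri$ it follows from \eqref{eq:wt} and the smoothness of $U_{\mathrm{tri}}\to\cT^n$.

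\emph{The components of $\Xtri$ lie in $Z_\bk$.}
Let $R/\fp$ be such a component. By \cite[Cor.~6.3.10]{KPX}, there is a proper birational modification of $\Xtri\cap\mathfrak{U}$ over which $D\invt$ has a triangulation of parameter $\underline\delta$. Pass to a suitable branch at a point above $x$, as in \cite[Prop.~3.7.2]{BHS3} and \cite[\S3.5]{Wu}. We obtain a local embedding of $R/\fp$ into a complete noetherian local domain $B$, with residue field finite over $L$, and compatible triangulations over the artinian quotients of $B$.

By \S\ref{ss:deform}, these give an invariant flag $F$ in $B^n$ with scalars $\phi_i$ and $\theta_{\tau,i}$. By (b), \eqref{eq:sen} and \eqref{eq:wt},
\[
\prod_j\det(T+j-\theta_\tau\mid\gr^j_\tau)=\prod_i(T-k_{\tau,i}-\theta_{\tau,i}).
\]
Since the $\theta_{\tau,i}$ are algebraically independent, the eigenvalues of $\theta_\tau$ on $\gr_\tau^j$ are exactly the $\theta_{\tau,i}$ with $k_{\tau,i}=-j$. So the generic point of $B$ lies in the image of the locus of $\tZ$ without coincidences, hence in $Z_\bk$.

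\emph{The components of $Z_\bk$ lie in $\Xtri$.}
Let $R/\fp$ be such a component. The closure in $\tZ$ of the locus without coincidences is proper and birational over $Z_\bk$. So $R/\fp$ again embeds in a domain $B$ as above, which carries an invariant flag with scalars $\phi_i$ and $\theta_{\tau,i}$. This gives compatible triangulations of $D_A\invt$ of parameter $\underline\delta_A$, for the artinian quotients $A$ of $B$.

Choose $c$ such that the integral Sen weights of all the $t^{-c}D^{(i)}_x$ are $\le0$. Then $H^0(t^{-c}D^{(i)}_A)=H^0(D^{(i)}_A\invt)$. Let $C_i^\bullet$ be the complex attached to $t^{-c}D^{(i)}$. The determinant of the $i$-th step of the triangulation gives a free submodule of rank one in $H^0(C_i^\bullet\otimes A)$, compatibly in $A$. Hence $H^0(C_i^\bullet\otimes B)\ne0$.

Let $\mathfrak{Z}\subset\mathfrak{U}$ be the Zariski closed set where (b) holds and none of the maps $C_i^0\to C_i^1$ is injective on the fiber. The identity (b) holds on $Z_\bk$ by \eqref{eq:sen}. So $\Spec\,R/\fp$ maps to an irreducible component $\mathfrak{Z}_0$ of $\mathfrak{Z}$, and the weights are algebraically independent on $\mathfrak{Z}_0$. It remains to show that $\mathfrak{Z}_0\subset\Xtri$.

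Fix $\tau$. Call a point \emph{general} if the numbers $\sum_{j\in J}\wt_\tau(\delta_j)$, for $J\subset\{1,\dots,n\}$, are pairwise distinct modulo $\Z$. An irreducible affinoid is not a countable union of proper Zariski closed subsets, by Noether normalization and Baire's theorem. So the general points are Zariski dense in $\mathfrak{Z}_0$.

At a general point $z$, put $M=D_z\invt$. Then $W_\tau(M)=\bigoplus_jW_j$, where $W_j$ has rank one and weight $\wt_\tau(\delta_j)$ modulo $\Z$. As $z\in\mathfrak{Z}$, there are subobjects $Q_i\simeq\cR_{k(z)}(\delta_1\cdots\delta_i)\invt$ of $\wedge^iM$. Comparing weights gives $W_\tau(Q_i)=W_1\wedge\dots\wedge W_i$. Let $M_i$ be the kernel of the map $M\to\wedge^{i+1}M\otimes Q_i^{-1}$ given by the wedge product. Then $W_\tau(M_i)=W_1\oplus\dots\oplus W_i$. Since $W_\tau$ is exact and faithful, the $M_i$ form a flag with $\det M_i=Q_i$.

So the $D_z\cap M_i$ form a triangulation of $D_z$ whose parameter differs from $\underline\delta$ by algebraic characters. We may assume that $z$ is general for every $\tau$. Then (b) forces these algebraic characters to be trivial. The parameter $\underline\delta$ is regular, so $z\in U_{\mathrm{tri}}$. Hence $\mathfrak{Z}_0\subset\Xtri$.
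\end{proof}

\subsection{The Cohen--Macaulay sheaves}\label{ss:sheaves}
Now let $C_i^\bullet$ denote the complex attached to $D^{(i)}$ itself. Locally, the sheaf $\cL_i$ of \S\ref{ss:main} is the kernel of the pullback of $C_i^0\to C_i^1$ to $\Xn$. So it is coherent and reflexive. Its rank is at least one, because $H^0(D^{(i)}_z)\ne0$ for $z\in U_{\mathrm{tri}}$.

Let $x\in\Xtri$, and let $B$ be the normalization of an irreducible component of the common quotient of $R$ in Theorem \ref{thm:model}. By excellence, $B$ is a power series ring over a completed local ring of $\Xn$, and also over a completed local ring of the normalization of $Z_\bk$. The flag $F$ is defined over $\mathrm{Frac}\,B$.

\begin{lemma}\label{lem:lines}
The module $\cL_i\otimes B$ is isomorphic to the intersection of $\wedge^iB^n$ with the line $\det F_i\subset\wedge^i(\mathrm{Frac}\,B)^n$. In particular $\cL_i$ has rank one.
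\end{lemma}

\begin{proof}
By flatness, $\cL_i\otimes B=H^0(C_i^\bullet\otimes B)$. Fix $\tau$, and let $A$ be an artinian quotient of $B$. Applying $W_\tau$ embeds $H^0(D^{(i)}_A)$ in the module of $G_K$-equivariant maps
\[
W_\tau\big(\cR_A(\delta_{A,1}\cdots\delta_{A,i})\invt\big)\to\wedge^iW_\tau(M_A).
\]
The functor $D_{\mathrm{pdR}}$ is a tensor equivalence on almost de Rham representations. Fix isomorphisms between those tensor products of the $W_s$ that have the same weight modulo $\Z$. Fix also compatible generators of the rank one modules $V_\tau(\cR_A(\delta_{A,j})\invt)$. We obtain an $A$-linear injection
\[
H^0(C_i^\bullet\otimes A)\hookrightarrow\wedge^iA^n,
\]
functorial in $A$. On its image, $\nu_\tau$ (acting as a derivation) is multiplication by $\sum_{j\le i}(\theta_{\tau,j}-s_{\tau,a_j})$. Passing to the limit, we get the same injection for every quotient $A$ of $B$.

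Take $A=B$. By the algebraic independence of the $\theta_{\tau,j}$, this eigenspace of $\nu_\tau$ over $\mathrm{Frac}\,B$ is the line $\det F_i$. It remains to see that the image is saturated. Suppose that $v\in H^0(C_i^\bullet\otimes B)$ maps into $f\cdot\wedge^iB^n$, where $f\ne0$. By injectivity for $A=B/f$, we have $v=fv'$ with $v'\in C_i^0\otimes B$. As $C_i^1\otimes B$ is torsion free, $v'$ is a cocycle.
\end{proof}

\begin{theorem}\label{thm:CM}
Under Theorem \ref{thm:model}, the direct images of $\cS^+$ and $\cS$ to $\Xtri$ correspond to the sheaves $S^+$ and $S$ of Theorem \ref{thm:push}. The sheaves $\cS^+$ and $\cS$ are maximal Cohen--Macaulay, and they are flat over $(\mathbb{A}^n)^\Sigma$ via the weight map. The variety $\Xtri$ is regular in codimension one.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:codim1} and flatness, the complement of the preimage of $Z^\circ$ in $\Spec\,B$ has codimension at least two. On this preimage $\det F_i$ is a subbundle of $\wedge^i\cO^n$, so it agrees with $\cL_i$ by Lemma \ref{lem:lines}. Thus $\cS^+$ agrees there with $\cO(d\rho)$, and $\cS$ agrees with $\omega(-d\rho)$.

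By Theorem \ref{thm:push}, $S^+$ and $S$ are the direct images of the reflexive extensions of these line bundles to the normalization of $Z_\bk$. Reflexive modules that agree outside codimension two are isomorphic. This proves the first assertion.

The Cohen--Macaulay property is unaffected by completion, by adjoining power series variables, and by finite direct images. So it passes from $S^+$ and $S$ to $\cS^+$ and $\cS$. By Lemma \ref{lem:dim} and \eqref{eq:wt}, the fibers of the weight map on $\Xtri$ have dimension at most $e-dn$. A maximal Cohen--Macaulay module whose fibers over a regular base have the expected dimension is flat over that base. Regularity in codimension one follows from Proposition \ref{prop:codim1} and Theorem \ref{thm:model}.
\end{proof}

\begin{corollary}\label{cor:distinct}
Let $x=(r,\underline\delta)\in\Xtri$, and assume that the classes $a_1,\dots,a_n$ are pairwise distinct. Then $\Xn$ is Cohen--Macaulay above $x$. If moreover, for each $\tau$, the weights $\wt_\tau(\delta_i)$ are pairwise distinct, then $\Xtri$ is normal and Cohen--Macaulay at $x$.
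\end{corollary}

\begin{proof}
Near $y$ the $\phi_i$ are distinct, so $F$ is a function of $\Phi$ and the $\phi_i$. Hence $\cO(d\rho)$ extends to a line bundle on $Z_\bk$ near $y$. By Theorem \ref{thm:push}, $S^+$ is then locally isomorphic to the structure sheaf of the normalization of $Z_\bk$. So the normalization is Cohen--Macaulay.

If the weights are distinct, then by \eqref{eq:sen} the operator $\theta_\tau$ has distinct eigenvalues on each $\gr^j_\tau$ near $y$. So $F'_\tau$ is a function of $\theta_\tau$, $\Fil_\tau$ and the $\theta_{\tau,i}$, and $\pi:\tZ\to A_\bk$ is a closed immersion near $y$. Therefore $S^+=\pi_*\cO_{\tZ}(d\rho)$ is locally generated by one element. The normalization of $\cO_{Z_\bk,y}$ is thus a cyclic module, and so it equals $\cO_{Z_\bk,y}$. We conclude by Theorem \ref{thm:model}.
\end{proof}

\end{document}
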